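# A disproof of Higman's conjecture on fixed-point-free automorphisms, with new bounds in Kreknin's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Higman's conjecture asserts that a finite group or Lie ring with a fixed-point-free automorphism of odd prime order $p$ has nilpotency class at most $(p^2-1)/4$. It is known for $p\le 7$. We show that it fails for every prime $p\ge 11$. In fact no polynomial bound holds: the class can exceed $4^{\sqrt p}$ for all large $p$. We also reduce Kreknin's bound on the derived length of a $\mathbb Z/n$-graded Lie ring with trivial zero component from order $2^n$ to order $2^{n/2}$. For torsion-free gradings with $d$ components, we reduce the class bound from $d^{2^d}$ to $2^d-1$.

## 1. Introduction

A grading $L=\bigoplus_{\gamma\in\Gamma}L_\gamma$ of a Lie ring by an abelian group is *regular* if $L_0=0$. Its *support* is $\{\gamma:L_\gamma\ne0\}$. Define:

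- *Higman's function* $h(p)$, the largest nilpotency class of a Lie ring with a regular $\mathbb Z/p$-grading, for $p$ prime;
- *Kreknin's function* $k(n)$, the largest derived length of a Lie ring with a regular $\mathbb Z/n$-grading.

The number $h(p)$ also bounds the class of every Lie ring and every finite group with a fixed-point-free automorphism of order $p$; see [H, Kh]. Our lower bounds hold in all three settings.

### Previously known results

Higman [H] proved in 1957 that $h(p)$ is finite, that $h(p)\ge (p^2-1)/4$ for odd $p$, and that $h(5)=6$. The value $h(3)=2$ is elementary, and Scimemi proved $h(7)=12$; see [Shu]. *Higman's conjecture* is the assertion
$$h(p)=\frac{p^2-1}{4}\qquad\text{for every odd prime }p.$$
It is recorded as open for $p\ge11$ in [M]. I know of no earlier improvement of Higman's lower bound.

Kreknin [Kr] proved that $k(n)\le 2^n-2$. This was refined by Shumyatsky, Tamarozzi and Wilson [STW], but to my knowledge all previous general bounds have order $2^n$. Kreknin and Kostrikin [KK] proved that a Lie ring of derived length $s$ with a regular $\mathbb Z/p$-grading has class at most
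$$1+(p-1)+\dots+(p-1)^{s-1}. \tag{1}$$

Moens [M] replaced the order of an automorphism by a polynomial identity that it satisfies, and treated the set of roots as the support of a grading. For an arithmetically-free set of $d$ roots he obtained the class bound $d^{2^d}$, using Shalev's bound $2^d$ on the derived length [Sha]. These are still the general bounds in the recent paper of Burde and Moens [BM].

### New results

**Theorem A.** Let $r_0,\dots,r_J$ be non-negative integers and let $n$ be an integer with
$$r_0+\sum_{j=1}^J j\,r_j\le n-2 .$$
Put $C=\prod_{j=0}^J(r_j+1)$ and $s=1+\#\{j:r_j>0\}$. Each of the following exists with nilpotency class exactly $C$ and derived length exactly $s$:

1. a finite-dimensional Lie algebra with a regular $\mathbb Z/n$-grading, over any field;
2. a finite-dimensional complex Lie algebra with a fixed-point-free automorphism of order $n$;
3. a finite $q$-group with such an automorphism, for any prime $q\nmid n$;
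4. a finitely generated torsion-free nilpotent group with such an automorphism.

**Corollary B.**

1. For every prime $p\ge5$, we have $h(p)\ge (p-1)(p-3)/2$. Hence **Higman's conjecture is false for every prime $p\ge 11$.**
2. As $p\to\infty$,
$$h(p)\ge \exp\big((\kappa-o(1))\sqrt p\,\big),\qquad \kappa=\Big(2\sum_{m\ge1}\ln^2(1+1/m)\Big)^{1/2}\approx1.398>\ln 4 .$$
3. For every $n\ge3$, we have $k(n)\ge\lfloor\sqrt{2n}\rfloor$.
4. For each fixed $s\ge 2$, the bound (1) is sharp up to a factor depending only on $s$.

The first few counterexamples are as follows.

| $p$ | $(r_0,r_1,\dots)$ | class obtained | conjectured maximum |
|---|---|---|---|
| 11 | $(3,4,1)$ | 40 | 30 |
| 13 | $(3,3,1,1)$ | 64 | 42 |
| 17 | $(4,4,2,1)$ | 150 | 72 |
| 19 | $(5,5,2,1)$ | 216 | 90 |
| 23 | $(5,5,2,1,1)$ | 432 | 132 |

**Theorem C.** Let $L$ be a Lie ring graded by an abelian group. Suppose that the support has at most $d$ elements, all of infinite order. Then $L$ has class at most $2^d-1$ and derived length at most $d$. For every $d\ge2$, there is such a Lie ring of class greater than $2^{\sqrt{2d}-2}$.

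**Theorem D.** For every $n\ge2$,
$$k(n)\le 2^{\lfloor n/2\rfloor}+2^{\lceil n/2\rceil-1}-2 .$$
Consequently $h(p)<p^{\,2^{(p+1)/2}}$ for every odd prime $p$.

### Method and credits

Our examples can be described in terms of an idea of [M]: forget the order of the automorphism and study only the set of roots of an identity it satisfies. That paper mentions Higman's conjecture only as background. Here we take root sets $\{\zeta^x:x\in X\}$, where $X\subset\mathbb Z\setminus\{0\}$ and $\zeta$ is a free parameter. We construct examples of large class with $X$ in a short interval, and only then specialize $\zeta$ to a root of unity. For Theorem D we go the other way and lift a cyclic grading to the integers.

The examples are modelled on Kaloujnine's triangular description of the Sylow subgroups of symmetric groups [Ka]. Their auxiliary odd variables are the usual Grassmann envelope device. The recursion in Lemma 4 resembles the Dlab–Ringel bound for the Loewy length of a quasi-hereditary algebra [DR]. The distinction in Section 5 between sums of residues that do and do not exceed $n$ comes from Kreknin's proof.

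Theorem A and all the lower bounds are proved from first principles.

## 2. Triangular automorphisms of an exterior algebra

Let $R$ be an integral domain. Fix disjoint non-empty finite sets of variables $\Theta_1,\dots,\Theta_s$, called *blocks*, with $\Theta_s=\{z\}$. Put
$$C_i=\prod_{j<i}\big(|\Theta_j|+1\big),\qquad C=C_s .$$
Let $T$ be a set of $C$ further variables, called *tags*.

Let $E$ be the exterior algebra over $R$ on all these variables. A *monomial* is a product of distinct variables. Monomials, taken up to sign, form a basis of $E$. A monomial is *odd* if it has an odd number of factors.

For $0\le i\le s$, let $E_i$ be the unital subalgebra generated by $T\cup\Theta_1\cup\dots\cup\Theta_i$. Let $O_i$ be the span of the odd monomials in $E_i$.

Elements of $O_s$ anticommute and have square zero, in every characteristic. Hence any assignment of elements of $O_s$ to the variables extends uniquely to an algebra endomorphism of $E$. It also extends uniquely to an ordinary derivation of $E$. Define:

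- $G$, the set of $R$-algebra endomorphisms $g$ that fix the tags and satisfy $g(\theta)-\theta\in O_{i-1}$ for all $i$ and all $\theta\in\Theta_i$;
- $L$, the set of $R$-linear derivations $D$ that kill the tags and satisfy $D(\theta)\in O_{i-1}$ for all $i$ and all $\theta\in\Theta_i$.

These maps preserve every $E_i$ and every $O_i$. So $L$ is a Lie algebra under the ordinary commutator, and $G$ is closed under composition.

The inverse of $g\in G$ is constructed block by block. If $g(\theta)=\theta+f$ with $f\in O_{i-1}$, set $g^{-1}(\theta)=\theta-g^{-1}(f)$. Thus $G$ is a group.

The *coordinates* of $g\in G$ are the coefficients of the odd monomials $u\in O_{i-1}$ in $g(\theta)-\theta$, for $\theta\in\Theta_i$. They are indexed by the pairs $(\theta,u)$, they determine $g$, and they can be chosen freely in $R$.

For $\theta\in\Theta_i$ and $u\in O_{i-1}$, let $D_{\theta,u}\in L$ send $\theta$ to $u$ and kill the other variables. Let $g_{\theta,u}\in G$ send $\theta$ to $\theta+u$ and fix the other variables. The map $D_{\theta,u}$ replaces $\theta$ by $u$ in each monomial containing $\theta$, and kills every other monomial. Therefore
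$$g_{\theta,u}=1+D_{\theta,u},\qquad g_{\theta,u}\,g_{\theta,u'}=g_{\theta,u+u'} .$$

We use the group commutator $[g,h]=ghg^{-1}h^{-1}$.

**Lemma 1.** Let $i<j$, $\theta\in\Theta_i$, $\theta'\in\Theta_j$, $u\in O_{i-1}$ and $f\in O_{j-1}$. Put $f'=D_{\theta,u}(f)$. Then
$$[D_{\theta,u},D_{\theta',f}]=D_{\theta',f'},\qquad [g_{\theta,u},g_{\theta',f}]=g_{\theta',f'} .$$

*Proof.* The derivation $D_{\theta',f}$ kills $E_{j-1}$, which contains $\theta$ and $u$. Evaluating on the variables gives the first formula.

The automorphism $g=g_{\theta,u}$ preserves $E_{j-1}$ and fixes the variables in $\Theta_j,\dots,\Theta_s$. The automorphism $g_{\theta',f}$ is the identity on $E_{j-1}$. Hence $g\,g_{\theta',f}\,g^{-1}=g_{\theta',g(f)}$. Since $g(f)-f=f'$, the second formula follows. ∎

**Proposition 2.** Both $G$ and $L$ are nilpotent of class exactly $C$.

*Proof.* Give the tags *height* $0$ and the variables in $\Theta_i$ height $C_i$. The height of a monomial is the sum of the heights of its factors. Since $|\Theta_j|\,C_j=C_{j+1}-C_j$, the product of all variables in $\Theta_1\cup\dots\cup\Theta_{i-1}$ has height
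$$\sum_{j<i}|\Theta_j|\,C_j=C_i-1 . \tag{2}$$
This is the largest height that occurs in $E_{i-1}$.

*Upper bound.* Both $G$ and $L$ act faithfully on $V=E_{s-1}\oplus Rz$, whose monomials have heights between $0$ and $C$. Let $\mathcal N$ be the ring of linear maps $V\to V$ sending each monomial to a combination of monomials of smaller height. Then $\mathcal N^{C+1}=0$. By (2), $L$ embeds in $\mathcal N$ and $G$ embeds in $1+\mathcal N$. So both have class at most $C$.

*Lower bound.* Let $f\in O_{s-1}$ be an odd monomial of height $a>0$ that omits at least one tag. Let $i$ be the least index such that $f$ contains a variable $\theta\in\Theta_i$.

Let $u$ be the product of all variables in $\Theta_1\cup\dots\cup\Theta_{i-1}$. If this product is even, multiply it by a tag not occurring in $f$. Then $u\in O_{i-1}$, and $u$ has no variable in common with $f$.

It follows that $D_{\theta,u}(f)$ is a non-zero odd monomial. It contains at most one more tag than $f$. By (2), its height is
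$$a-C_i+(C_i-1)=a-1 .$$

Now let $f_0$ be the product of all variables in $\Theta_1\cup\dots\cup\Theta_{s-1}$, multiplied by one tag if that is needed to make it odd. Its height is $C-1$. Since there are $C$ tags, we can apply the preceding step $C-1$ times. This gives non-zero odd monomials $f_0,f_1,\dots,f_{C-1}$.

By Lemma 1, $g_{z,f_{j+1}}$ is the commutator of an element of $G$ with $g_{z,f_j}$. So $g_{z,f_{C-1}}\ne1$ is a commutator of weight $C$ in $G$. In the same way, $D_{z,f_{C-1}}\ne0$ is a commutator of weight $C$ in $L$. ∎

**Proposition 3.** Both $G$ and $L$ have derived length exactly $s$.

*Proof.* Let $G_i$ be the kernel of the action of $G$ on $E_i$. Then $G_0=G$ and $G_s=1$. The map $g\mapsto(g(\theta)-\theta)_{\theta\in\Theta_i}$ induces an isomorphism
$$G_{i-1}/G_i\cong (O_{i-1},+)^{|\Theta_i|}. \tag{3}$$
So $G$ has derived length at most $s$. The same argument applies to $L$.

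For the lower bound, choose $\theta_i\in\Theta_i$ for each $i$. We prove the following by induction on $j$.

> If $0\le j<l\le s$ and $S$ is a set of $2^j$ tags, then there is an odd monomial $f$, equal to $\theta_{j+1}\cdots\theta_{l-1}$ times some tags from $S$, such that $g_{\theta_l,f}\in G^{(j)}$ and $D_{\theta_l,f}\in L^{(j)}$.

Signs do not matter here, since $g_{\theta,-f}=g_{\theta,f}^{-1}$. For $j=0$, use one tag or none, according to parity.

For the inductive step, let $j+1<l$ and split a set of $2^{j+1}$ tags into two halves. The statement for $(j,j+1)$ and the first half gives an odd monomial $u$ consisting only of tags. The statement for $(j,l)$ and the second half gives a monomial $f$ containing $\theta_{j+1}$. By Lemma 1, the monomial $D_{\theta_{j+1},u}(f)$ has the required properties for $(j+1,l)$.

Since $2^{s-1}\le C$, we may take $(j,l)=(s-1,s)$. Thus $G^{(s-1)}\ne1$ and $L^{(s-1)}\ne0$. ∎

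## 3. Proofs of Theorem A and Corollary B

### Proof of Theorem A

Put $N=r_0+\sum_{j\ge1}jr_j$. We choose the blocks in the following order, omitting empty ones, and give each variable an integer *weight* $w$:

- $r_J$ variables of weight $J$, then $r_{J-1}$ of weight $J-1$, and so on, down to $r_1$ of weight $1$;
- then $r_0$ variables of weight $-1$;
- finally $z$, of weight $-(r_0+1)$.

Tags have weight $0$, and weights add on monomials. Weight is unrelated to the height used above. The numbers $C$ and $s$ of Section 2 are now those of Theorem A.

The derivations $D_{\theta,u}$, with $u$ running through the permitted odd monomials, form a basis of $L$. Each changes weights by
$$\deg D_{\theta,u}=w(u)-w(\theta).$$
This defines a $\mathbb Z$-grading of $L$. Let $X$ be its support. There are three cases.

1. Suppose $w(\theta)=j\ge1$. If $u$ consists of tags, the degree is $-j$. Otherwise $u$ contains a variable of weight greater than $j$ and none of negative weight, so the degree lies in $[1,N]$.
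2. Suppose $\theta$ is one of the $r_0$ variables of weight $-1$. Then $0\le w(u)\le N$, so the degree lies in $[1,N+1]$.
3. Suppose $\theta=z$. Then $-r_0\le w(u)\le N-r_0$, so the degree lies in $[1,N+1]$. The value $w(u)=-r_0$ occurs, and gives degree $1$.

Therefore
$$1\in X\subseteq\{-j: j\ge1,\ r_j>0\}\cup\{1,\dots,N+1\}. \tag{4}$$
Since $N+1<n$, no element of $X$ is divisible by $n$. Reducing degrees modulo $n$ gives a regular $\mathbb Z/n$-grading. With Propositions 2 and 3, this proves part 1.

Now suppose that $R$ contains a primitive $n$th root of unity $\zeta$. Let $\tau$ be the automorphism of $E$ that multiplies each monomial $u$ by $\zeta^{w(u)}$. For $g\in G$,
$$(\tau g\tau^{-1})(\theta)-\theta=\zeta^{-w(\theta)}\,\tau\big(g(\theta)-\theta\big).$$
So conjugation by $\tau$ is an automorphism $\varphi$ of $G$. It multiplies the coordinate indexed by $(\theta,u)$ by $\zeta^{w(u)-w(\theta)}$.

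By (4), none of these multipliers equals $1$, and one of them equals $\zeta$. Since $R$ is a domain, a fixed point of $\varphi$ has all coordinates zero. Hence $\varphi$ is fixed-point-free, and it has order exactly $n$. Conjugation by $\tau$ acts on the basis of $L$ with the same multipliers.

For part 2, take $R=\mathbb C$. For part 3, take a finite field of characteristic $q$ containing $\zeta$; then $|G|$ is a power of $|R|$. For part 4, take $R=\mathbb Z[\zeta]$; then the factors (3) are free abelian of finite rank. ∎

### Proof of Corollary B

**Part 1.** Take $(r_0,r_1,r_2)=\big(\tfrac{p-5}2,\tfrac{p-3}2,1\big)$. Then $N=p-2$ and $C=(p-1)(p-3)/2$. This exceeds $(p^2-1)/4$ exactly when $p>7$.

At $p=7$ it equals the known value $12$. The choice $(r_0,r_1)=\big(\tfrac{p-3}2,\tfrac{p-1}2\big)$ recovers Higman's lower bound.

**Part 2.** Put $\ell_m=\ln(1+1/m)$. Fix $M$ and put $S=\sum_{m\le M}\ell_m^2$. For $x>0$, define
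$$J_m=\lfloor x\ell_m\rfloor,\qquad r_0=0,\qquad r_j=\#\{m\le M:J_m\ge j\}\quad(j\ge1).$$
The sequence $J_m$ is non-increasing, so
$$\ln(r_j+1)=\sum_{m\le r_j}\ell_m=\sum_{m\le M,\ J_m\ge j}\ell_m .$$
With implied constants depending only on $M$, we obtain
$$\ln C=\sum_{m\le M}J_m\ell_m=xS+O(1),\qquad N=\sum_{m\le M}\frac{J_m(J_m+1)}2=\frac{x^2S}{2}+O(x).$$
Take $x=\sqrt{2p/S}-A$, where $A$ is a sufficiently large constant depending on $M$. For large $p$ we have $N\le p-2$, and hence $\ln h(p)\ge\sqrt{2Sp}-O(1)$. Letting $M\to\infty$ proves the claim.

**Part 3.** Take $r_0=\dots=r_J=1$, where $J\ge0$ is maximal subject to $1+J(J+1)/2\le n-2$. Maximality gives $(J+1)(J+2)\ge2n-4$, so $(J+3)^2>2n$. The derived length is $J+2\ge\lfloor\sqrt{2n}\rfloor$.

**Part 4.** Take $r_0=\dots=r_{s-2}=\lfloor(p-2)/s^2\rfloor$. Then $N\le p-2$, the derived length is at most $s$, and the class is at least $\big((p-2)/s^2\big)^{s-1}$. ∎

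## 4. Ordered gradings: proof of Theorem C

Let $K$ be a Lie ring with a regular grading by a totally ordered abelian group, and let $V$ be a graded left $K$-module. Every non-zero homogeneous element of $K$ has positive or negative degree. We use the following observation.

> $(*)$ Every non-empty product of homogeneous elements of $K$, acting on $V$, is an integer combination of non-empty products in which all positive factors stand to the left of all negative factors.

This follows from $xy=yx+[x,y]$, by induction on the length and then on the number of wrongly ordered pairs. Regularity ensures that $[x,y]$ is positive, negative or the zero element.

A *walk* in $V$ is a finite sequence $v_1,v_2,\dots$ of non-zero homogeneous elements such that $v_{i+1}=x_iv_i$ for homogeneous $x_i\in K$.

**Lemma 4.** Suppose that at most $d$ of the components $V_\gamma$ with $\gamma\le\mu$ are non-zero. Then every walk in $V$ has at most $2^d-1$ terms of degree at most $\mu$.

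*Proof.* We use induction on $d$. If there are no such components, the claim is clear. Otherwise let $\nu\le\mu$ be the least degree occurring in $V$.

Let $W'$ be the span of all $x_1\cdots x_rv$ with $r\ge1$, $v\in V_\nu$ and the $x_i$ homogeneous. Put $W=V_\nu+W'$. Both are graded submodules, and $KW\subseteq W'$.

Negative elements kill $V_\nu$. So by $(*)$, all degrees in $W'$ are greater than $\nu$. Thus $W'$ and $V/W$ each have at most $d-1$ non-zero components of degree at most $\mu$.

In any walk, the terms outside $W$ form an initial segment, and their images form a walk in $V/W$. The terms after the first term in $W$ form a walk in $W'$. The number of terms of degree at most $\mu$ is therefore at most
$$(2^{d-1}-1)+1+(2^{d-1}-1)=2^d-1 .\qquad∎$$

*Proof of Theorem C.* Factor the grading group by its torsion subgroup. The resulting grading is regular and has at most $d$ non-zero components. A torsion-free abelian group can be totally ordered, so Lemma 4 applies to the adjoint module, with $\mu$ the largest degree.

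A non-zero commutator $[x_c,[\dots,[x_2,x_1]\dots]]$ of homogeneous elements gives a walk with $c$ terms. Hence $c\le2^d-1$. Such commutators span $\gamma_c(L)$, so $\gamma_{2^d}(L)=0$. Since $L^{(d)}\subseteq\gamma_{2^d}(L)$, the derived length is at most $d$.

For the lower bound, use the $\mathbb Z$-graded algebra of Section 3 with $r_0=\dots=r_J=1$. It has class $2^{J+1}$. By (4), its support omits $0$ and has at most $1+(J+1)(J+2)/2$ elements. Choose $J\ge0$ maximal such that this number is at most $d$. Then $(J+2)(J+3)\ge2d$, so $J+1>\sqrt{2d}-2$. ∎

In the language of polynomial identities, this gives the following.

**Corollary 5.** Let $L$ be a Lie algebra over a field, and let $f$ be a non-zero polynomial with $d$ distinct roots in the algebraic closure. Then $L$ has class at most $2^d-1$ in each of these cases:

1. $f(\alpha)=0$ for an automorphism $\alpha$ of $L$, and no root of $f$ is a root of unity;
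2. the characteristic is zero, $f(D)=0$ for a derivation $D$ of $L$, and $f(0)\ne0$.

*Proof.* Extend scalars to the algebraic closure. The generalized eigenspaces grade $L$ by the multiplicative group of the field in case 1, and by its additive group in case 2. In both cases every element of the support has infinite order. ∎

Case 1 includes the Anosov polynomials considered in [M].

## 5. Cyclic gradings: proof of Theorem D

Let $L$ be a Lie ring with a regular $\mathbb Z/n$-grading.

### A lowest weight module

Form the loop ring
$$K=\bigoplus_{i\in\mathbb Z}L_{i\bmod n}\,t^i\subseteq L[t,t^{-1}].$$
It has a regular $\mathbb Z$-grading. So $K=K_+\oplus K_-$ additively, where $K_+$ and $K_-$ are the subrings of positive and negative degrees.

Let $U(K)$ be the universal enveloping ring. Put $M=U(K)/U(K)K_-$, and let $v\in M$ be the image of $1$. The module $M$ is $\mathbb Z$-graded. By $(*)$, the submodule $M_+=KM$ has only positive degrees.

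We use the Poincaré–Birkhoff–Witt theorem over $\mathbb Z$: *for every Lie ring $K$, the canonical map from the symmetric algebra $S(K)$ to $\operatorname{gr}U(K)$ is an isomorphism.* This form is due to Lazard and Cartier; see [C, Hg].

**Lemma 6.** If $y\in K_+$ and $yv=0$, then $y=0$.

*Proof.* The multiplication map $U(K_+)\otimes U(K_-)\to U(K)$ respects the standard filtrations. Consider
$$S(K)=S(K_+)\otimes S(K_-)\longrightarrow\operatorname{gr}\big(U(K_+)\otimes U(K_-)\big)\longrightarrow\operatorname{gr}U(K).$$
The first map is surjective and the composite is bijective. So the second map is bijective, and hence so is the multiplication map.

The multiplication map is right $U(K_-)$-linear. Therefore $u\mapsto uv$ is a bijection $U(K_+)\to M$. Finally, $K_+$ embeds in $U(K_+)$ by the same theorem. ∎

### Commutator trees

Represent a non-zero iterated commutator of homogeneous elements of $L$ by a rooted binary tree. Every node $x$ represents a non-zero homogeneous element. Write its degree as $a(x)\in\{1,\dots,n-1\}$.

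If $x$ has children $x'$ and $x''$, then $a(x')+a(x'')$ equals either $a(x)$ or $a(x)+n$. In the second case, call $x$ a *carry node*.

A *marking* selects one child of each carry node. A path from the root to a leaf is *admissible* if it passes to the marked child at every carry node it meets.

**Lemma 7.** For every non-zero commutator, every marking and every integer $m\ge0$, some admissible path has fewer than $2^m$ nodes $x$ with $a(x)\le m$.

*Proof.* We define integers $b(x)\equiv a(x)\pmod n$, working down from the root. At the root put $b=a$. At an internal node $x$, let $x'$ be the marked child if $x$ is a carry node, and either child otherwise. Let $x''$ be the other child, and put
$$b(x')=a(x'),\qquad b(x'')=b(x)-a(x').$$
Then $b(x)=b(x')+b(x'')$ at every internal node.

Along an admissible path we have $b=a$. If a path is not admissible, then its first step from a carry node to an unmarked child $x''$ gives $b(x'')=a(x'')-n<0$.

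Multiply the element at each leaf $x$ by $t^{b(x)}$. This gives a commutator $y$ in $K$ in which each node $x$ has degree $b(x)$. It equals the original commutator times a positive power of $t$. So $0\neq y\in K_+$, and $yv\ne0$ by Lemma 6.

Expand $y$ in $U(K)$ as a signed sum of products of its leaves. Each product arises by choosing, at every internal node, which child supplies the right-hand factor. At least one of these products acts non-trivially on $v$. Fix such a product and apply its factors to $v$ one at a time, from the right. The resulting vectors, excluding $v$ itself, form a walk in $M_+$.

Let $P$ be the path from the root that always passes to the child supplying the right-hand factor. For each $x\in P$, the leaves below $x$ are exactly the first factors to be applied. So $x$ corresponds to a term of the walk of degree $b(x)$. Distinct nodes of $P$ correspond to distinct positions in the walk.

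All degrees in $M_+$ are positive. Hence $b>0$ on $P$, so $P$ is admissible and $b=a$ on $P$. The module $M_+$ has at most $m$ non-zero components of degree at most $m$. By Lemma 4, at most $2^m-1$ nodes of $P$ satisfy $a(x)\le m$. ∎

### Proof of Theorem D

Put
$$m=\lfloor n/2\rfloor,\qquad m'=n-1-m=\lceil n/2\rceil-1,\qquad s=2^m+2^{m'}-2 .$$
Suppose that $L^{(s)}\ne0$. Then some commutator of homogeneous elements, whose tree is the complete binary tree of depth $s$, is non-zero. Every path from its root to a leaf has $2^m+2^{m'}-1$ nodes. Call a node *low* if $a(x)\le m$, and *high* otherwise.

Two players move a token from the root to a leaf. Player I chooses the child at carry nodes and tries to maximize the number of low nodes visited. Player II chooses the child at the other internal nodes and tries to minimize it. By backward induction, the game has a value $\ell$. Player I has a strategy guaranteeing at least $\ell$ low nodes, and Player II has a strategy guaranteeing at most $\ell$.

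A strategy for Player I is a marking. Lemma 7 therefore gives $\ell\le2^m-1$. So Player II has a strategy guaranteeing at least $2^{m'}$ high nodes.

Now negate the grading of $L$. This replaces $a(x)$ by $n-a(x)$. At each internal node,
$$(n-a(x'))+(n-a(x''))-(n-a(x))=n-\big(a(x')+a(x'')-a(x)\big).$$
So the carry nodes of the new grading are exactly the non-carry internal nodes of the old one. The high nodes are exactly those whose new degree is at most $m'$.

Player II's strategy is thus a marking for the new grading in which every admissible path has at least $2^{m'}$ nodes of degree at most $m'$. This contradicts Lemma 7. Hence $L^{(s)}=0$.

For an odd prime $p$ we obtain $k(p)\le2^{(p+1)/2}-2$. The stated bound on $h(p)$ now follows from (1). ∎

## 6. What remains open

Together with the known small cases, Corollary B shows that Higman's conjecture holds exactly for $p=3,5,7$. We have not determined the true growth of $h(p)$. Our lower bound is exponential in $\sqrt p$, while the upper bound is still doubly exponential in $p$. It also remains open whether $k(n)$ is bounded by a polynomial in $n$. Theorem C gives a linear bound for the torsion-free analogue of that question.
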